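\documentclass[leqno,10pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.175in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
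\newcommand{\cU}{\mathcal{U}}
\newcommand{\Spc}{\mathbf{Spc}}
\DeclareMathOperator{\Cons}{Cons}
\DeclareMathOperator{\Exit}{Exit}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator*{\colim}{colim}

\title{Constructible sheaves determine complex varieties up to deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a normal complex projective variety $X$ of dimension at least $2$ has a finite algebraic stratification whose $\infty$-category of constructible sheaves determines $X$ up to deformation and complex conjugation.
More precisely, any normal projective variety with an equivalent $\infty$-category of constructible sheaves is, up to conjugation, a fiber of a family over $\Qbar$ through $X$ that may be prescribed in advance.
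When $X$ is smooth, we also show that the homotopy equivalence underlying such an equivalence is a parallel transport in that family.
In particular, it is homotopic to a diffeomorphism.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Locally constant sheaves of spaces on a complex variety remember its homotopy type and nothing more.
For an algebraic geometer this is very little.
Homotopy equivalent smooth projective varieties need not be diffeomorphic, and diffeomorphic ones can have different Chern numbers \cite{Kot}.
Friedman and Morgan speculated that diffeomorphic algebraic surfaces are deformation equivalent \cite{FM}, but this is false \cite{Man}, even for simply connected surfaces \cite{CW}.
Rigidity theorems such as those of Siu \cite{Siu} and Catanese \cite{Cat} concern special varieties with large fundamental groups.

Now fix a stratification $X \to P$, and write $\Cons_P(X)$ for the $\infty$-category of $P$-constructible sheaves of spaces.
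This is still a homotopical object: Haine, Porta, and Teyssier proved in great generality that it is unchanged by stratified homotopy equivalences \cite{HPT}.
How much of $X$ can such an invariant see?
This paper answers the question for normal projective varieties with sufficiently fine stratifications.
The $\infty$-category $\Cons_P(X)$ determines the deformation type of $X$, up to complex conjugation, with no hypothesis on the fundamental group or the Kodaira dimension.

\subsection*{Statement of results}

A \emph{variety} is an irreducible quasi-projective complex variety.
We give it the analytic topology, but open, closed, and locally closed subsets are understood to be algebraic.
A \emph{stratification} of a projective variety is a Whitney stratification by finitely many smooth locally closed subvarieties; we name it by its poset of strata.
We write $\overline{Y}$ for the complex conjugate of $Y$, and $\Qbar$ for the algebraic closure of $\QQ$ in $\CC$.

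An equivalence $\Cons_P(X) \simeq \Cons_Q(Y)$ matches the strata of $X$ with those of $Y$.
For each locally closed union of strata $A \subset X$, with partner $A' \subset Y$, it also gives a homotopy equivalence $\Phi_A \colon A \to A'$ (see \S\ref{subsec:comparisons}).
If the equivalence comes from a stratified homotopy equivalence, then $\Phi_A$ is the restriction of that map.
The smooth case of our result is the easiest to state.

\begin{theorem}\label{thm:smooth}
Let $X$ be a smooth projective variety of dimension at least $2$.
There is a stratification $P_0$ of $X$ with the following property.
Let $P$ be any refinement of $P_0$, let $Y$ be a normal projective variety with a stratification $Q$, and suppose given an equivalence
\[ \Cons_P(X) \simeq \Cons_Q(Y) . \]
Then $Y$ is smooth and deformation equivalent to $X$ or to $\overline{X}$, and $\Phi_X \colon X \to Y$ is homotopic to a diffeomorphism.
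\end{theorem}

\noindent Thus the abstract $\infty$-category $\Cons_P(X)$ determines the smooth structure of $X$, its Hodge numbers, and its Chern numbers.
The general result allows singularities, and lets us choose the family in advance.

\begin{theorem}\label{thm:main}
Let $\cX \to T$ be a projective morphism of schemes of finite type over $\Qbar$, and let $\cZ_1,\dots,\cZ_r \subset \cX$ be closed subschemes.
Let $t_0 \in T(\CC)$ be a point such that $X = \cX_{t_0}$ is a normal variety of dimension at least $2$.
Set $Z_i = (\cZ_i)_{t_0}$, and let $W_1,\dots,W_m \subset X$ be smooth locally closed subvarieties.

Then there is a stratification $P_0$ of $X$, in which all $Z_i$ and $W_j$ are unions of strata, with the following property.
For each refinement $P$ of $P_0$, each normal projective variety $Y$ with a stratification $Q$, and each equivalence $\Cons_P(X) \simeq \Cons_Q(Y)$, there exist:
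\begin{enumerate}
\item A point $t \in T(\CC)$ and a holomorphic or antiholomorphic isomorphism $\psi \colon Y \to \cX_t$ that carries each subset $Z_i'$ onto $(\cZ_i)_t$.
\item A path from $t_0$ to $t$ in $T(\CC)$, and a topological trivialization of $(\cX,\cZ_1,\dots,\cZ_r)$ along it, such that the resulting homeomorphism $g \colon X \to \cX_t$ carries each $W_j$ onto $\psi(W_j')$ and satisfies
\[ g|_{W_j} \simeq \psi \circ \Phi_{W_j} \colon W_j \to \psi(W_j') . \]
\end{enumerate}
\end{theorem}

\noindent In particular, $X$ and $Y$ are homeomorphic.
The extreme case $T = \Spec \Qbar$ is allowed.
There it says that $Y$ is isomorphic to $X$ or $\overline{X}$ and that, for smooth $X$, the map $\Phi_X$ is homotopic to a holomorphic or antiholomorphic isomorphism.

\begin{remark}
Several features of Theorem~\ref{thm:main} are forced.
\begin{enumerate}
\item Complex conjugation does not change the underlying stratified space.
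\item The field $\Qbar$ cannot be enlarged. If $\sigma$ is an automorphism of $\CC$ fixing $\Qbar$, then $(X,P)$ and its conjugate by $\sigma$ are stratified homeomorphic, because they are fibers of one family as in Recollection~\ref{rec:spread}.
\item The theorem fails for curves, since the stratified homotopy type of a smooth projective curve only records its genus and the number of marked points.
\item Sheaves of sets do not suffice, since they do not distinguish $X$ from $X \times \PP^1$.
\end{enumerate}
\end{remark}

\begin{warning}
By a suitable choice of $\cX$ and the $\cZ_i$, any stratification of $X$ given in advance is carried along by the deformation.
We do not prove this for the finer stratification $P$ itself.
Also, when $X$ is singular we identify $\Phi$ with a parallel transport only on smooth subvarieties.
\end{warning}

The closest earlier work is of two kinds, and our proof borrows from both.
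\begin{enumerate}
\item There are reconstruction theorems that use all subvarieties at once.
Voevodsky recovered normal varieties over finitely generated fields of characteristic $0$ from their \'etale topoi \cite{Voe}, and Barwick, Glasman, and Haine recast this in terms of \'etale exit paths \cite{BGH}.
Koll\'ar, Lieblich, Olsson, and Sawin recover a normal complex projective variety of dimension at least $2$ from its Zariski topology \cite{KLOS}.
Their output is an abstract scheme, which by Serre's examples \cite{Ser} does not determine the homotopy type.
The strategy of recovering addition of functions from divisors and pencils comes from this circle of ideas; see also \cite{BT}.
\item Pencils can be recognized topologically.
We use Arapura's version of this principle \cite{Ara}.
Catanese used it to prove that varieties isogenous to a product are determined by their topology up to deformation and conjugation \cite{Cat}.
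Bauer, Catanese, and Grunewald combined it with Belyi's theorem to distinguish Galois conjugate surfaces by their fundamental groups \cite{BCG}.
Our use of Belyi's theorem in \S\ref{subsec:belyi} is modeled on theirs.
\end{enumerate}

Here is the idea of the proof.
An equivalence of $\infty$-categories of constructible sheaves matches the pencils on $X$ and on $Y$ that have at least three fibers outside the open stratum.
From this we extract a partially defined field homomorphism $\CC(X) \to \CC(Y)$, whose domain exhausts $\CC(X)$ as $P$ gets finer.
It moves the constants by a partial homomorphism $\tau$.
The topology supplies more than $\tau$: for finite $B \subset \CC$, it gives a homotopy equivalence
\[ \theta_B \colon \CC \smallsetminus B \to \CC \smallsetminus \tau(B) . \]
Belyi's theorem then forces $\tau$ to fix algebraic numbers, so that $t = \tau(t_0)$ is a point of $T$.
An induction on transcendence degree shows that $\theta_B$ is obtained by dragging $B$ along a path in $T(\CC)$.
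This is the path in Theorem~\ref{thm:main}.

\subsection*{Linear overview}

Section~\ref{sec:background} fixes conventions and lists the results we quote.
Section~\ref{sec:functions} transfers rational functions from $X$ to $Y$.
In \S\ref{sec:lines} we construct the maps $\theta_B$ and show that $\tau$ fixes $\Qbar$.
Section~\ref{sec:fiber} identifies $Y$ with a fiber of the family.
In \S\ref{sec:transport} we construct the path and finish the proofs of Theorems~\ref{thm:smooth} and~\ref{thm:main}.

\section{Topological and algebraic background}\label{sec:background}

In \S\ref{subsec:comparisons} we restate the hypothesis of Theorem~\ref{thm:main} in terms of exit paths.
In \S\ref{subsec:groups} we collect facts about fundamental groups and families of varieties.
For the rest of the paper, $X$ is a fixed normal projective variety of dimension $n \geq 2$, and $K = \CC(X)$.

\subsection{Exit paths \& comparisons}\label{subsec:comparisons}

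\begin{recollection}
Whitney stratifications are conical \cite{Mat}.
So for a stratification $P$ of $X$, the exit paths form an $\infty$-category $\Exit(X,P) \subset \Sing(X)$, and
\[ \Cons_P(X) \simeq \Fun(\Exit(X,P),\Spc) \]
by \cite[Theorems A.6.4 \& A.9.3]{HA}.
All endomorphisms in $\Exit(X,P)$ are invertible, so it is idempotent complete.
Hence it is opposite to the full subcategory of those $F \in \Cons_P(X)$ for which $\Map(F,-)$ preserves colimits.
An equivalence $\Cons_P(X) \simeq \Cons_Q(Y)$ therefore amounts to an equivalence of exit-path $\infty$-categories.
\end{recollection}

\begin{definition}
A \emph{comparison} consists of a stratification $P$ of $X$, a normal projective variety $Y$ with a stratification $Q$, and an equivalence $\Phi \colon \Exit(X,P) \to \Exit(Y,Q)$.
We write $U \subset X$ for the open stratum.
\end{definition}

\begin{observation}\label{obs:comparison}
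The strata are connected, so $P$ is the poset of equivalence classes of objects of $\Exit(X,P)$.
Thus $\Phi$ induces an isomorphism $P \cong Q$, and a bijection $A \mapsto A'$ on unions of strata that preserves Boolean operations, closures, and irreducibility.

If $A$ is locally closed, then $\Phi$ restricts to an equivalence of full subcategories $\Exit(A) \to \Exit(A')$.
The inclusion $\Exit(A) \subset \Sing(A)$ is a weak homotopy equivalence \cite[Corollary A.9.4]{HA}.
We obtain homotopy equivalences $\Phi_A \colon A \to A'$, which form a natural equivalence of $\Spc$-valued functors of $A$.
We often drop the subscript.
For open unions of strata, $\Exit(A_1) \cup \Exit(A_2) = \Exit(A_1 \cup A_2)$.
So $\Phi$ also preserves relative cohomology and relative cup products for pairs of open unions of strata.

The top nonzero cohomology group of a projective variety lies in twice its dimension.
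Applying this to closures of strata shows that $A \mapsto A'$ preserves dimension.
In particular, a point $x$ that is a stratum has a partner $x' \in Y$.
Likewise a Weil divisor $F$ supported on $X \smallsetminus U$ has a partner $F'$, with the same multiplicities.
\end{observation}

\begin{convention}\label{conv:eventually}
A statement about comparisons holds \emph{eventually} if there is a stratification $P_0$ such that it holds for every comparison in which $P$ refines $P_0$.
Any finite collection of closed subsets consists of unions of strata for some stratification \cite[Th\'eor\`eme 2.2]{Ver}.
So each locally closed subset of $X$ is eventually a union of strata, and finitely many statements that hold eventually also hold eventually together.

We construct numbers and functions that depend on the comparison and are defined eventually.
\emph{Each individual assertion about them is meant to hold eventually}, with $P_0$ depending on the assertion.
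The auxiliary points, functions, and subvarieties of $X$ that we choose never depend on the comparison.
\end{convention}

\subsection{Background on fundamental groups \& families}\label{subsec:groups}

\begin{recollection}\label{rec:pi1}
We use the following facts.
\begin{enumerate}
\item A dense open subset of a normal variety surjects on $\pi_1$ \cite[\S0.7]{FL}.
\item A dominant morphism of smooth varieties is a fiber bundle over a dense open subset of the target \cite[Corollaire 5.1]{Ver}. So its image on $\pi_1$ has finite index, and it is surjective on $\pi_1$ if the general fiber is connected.
\item Let $f \colon A \to \PP^N$ be a morphism from a smooth variety, and let $L$ be a general linear subspace of codimension less than $\dim f(A)$. Then $f^{-1}(L)$ is irreducible and $\pi_1(f^{-1}(L)) \to \pi_1(A)$ is surjective \cite[Theorem 1.1]{FL}.
\item Let $V$ be a smooth variety, and let $\Sigma(V) \subset \Hom(\pi_1(V),\CC^\times)$ be the set of characters $\rho$ with $H^1(V;\rho) \neq 0$. The positive-dimensional irreducible components of $\Sigma(V)$ through $1$ are exactly the subgroups $g^*\Hom(\pi_1(C),\CC^\times)$, where $g \colon V \to C$ is a surjective morphism with connected general fiber onto a smooth curve of negative Euler characteristic \cite[Proposition V.1.7]{Ara}.
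\end{enumerate}
\end{recollection}

\begin{notation}
For a finite set $B \subset \CC$, write $\CC_B = \CC \smallsetminus B$.
For a unit $f$ on a variety $A$, write $[f] \in H^1(A;\ZZ)$ for the pullback of the standard generator of $H^1(\CC^\times;\ZZ)$.
\end{notation}

\begin{lemma}\label{lem:cancel}
Let $f \colon A \to \CC_B$ be a nonconstant morphism from a smooth variety, and let $k_1,k_2 \colon \CC_B \to \CC_{E}$ be continuous maps.
If $k_1 f \simeq k_2 f$, then $k_1 \simeq k_2$.
\end{lemma}

\begin{proof}
After conjugation, the two homomorphisms $\pi_1(\CC_B) \to \pi_1(\CC_{E})$ agree on a subgroup of finite index.
Roots in a free group are unique, so they agree everywhere.
The claim follows because $\CC_E$ is aspherical.
\end{proof}

\begin{recollection}[spreading out]\label{rec:spread}
The letter $R$ always denotes a finitely generated $\Qbar$-subalgebra of $\CC$.
Write $T_R$ for the space of $\Qbar$-algebra maps $R \to \CC$, and $t_0 \in T_R$ for the inclusion.
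The space $T_R$ is connected.

Any finite collection of subvarieties of $X$ and morphisms has a model over some $R$.
We write $A_t$ and $f_t$ for the fibers at $t \in T_R$ of the models of $A$ and $f$.
Enlarging $R$ allows us to pass to any dense open subscheme of $\Spec R$.
So we may assume that $R$ is smooth, and that all fibers share with the fiber at $t_0$ any given constructible property, such as normality, irreducibility, or degree.

We may also assume that the model of $X$ is topologically locally trivial over $T_R$, compatibly with the models of the given subvarieties.
Indeed, the Whitney conditions are algebraic \cite{Tei}, so the total space has an adapted Whitney stratification defined over $\Qbar$.
Its strata are smooth over a dense open subscheme of $\Spec R$, and there Thom's first isotopy lemma applies \cite{Mat,Ver}.
\end{recollection}

\section{Rational functions from exit paths}\label{sec:functions}

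In this section we associate to each $f \in K$ a rational function $f^\tau$ on $Y$.
We treat functions with irreducible general fiber in \S\ref{subsec:pencils}, and the general case in \S\ref{subsec:field}.

\subsection{Pencils}\label{subsec:pencils}

\begin{definition}
A nonconstant rational function is \emph{primitive} if all but finitely many of its fibers are irreducible, on some (equivalently, any) dense open set where it is regular.
M\"obius transforms of primitive functions are primitive.
\end{definition}

\begin{lemma}\label{lem:primitive}
Let $S$ be a finite set of nongeneric scheme-theoretic points of $X$, and let $\varphi \in K$ be regular at these points.
Given finitely many $\alpha_j \in K^\times$ and $\beta_j \in K$, there is a $g \in K$ such that $g - \varphi$ is regular and vanishes at each point of $S$, and each $\alpha_j g + \beta_j$ is primitive.
\end{lemma}

\begin{proof}
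Choose an affine open set containing $S$, with coordinates $y_1,\dots,y_N$, and a nonzero regular function $h$ on it that vanishes at $S$.
Put $g = \varphi + h(\lambda_0 + \sum_i \lambda_i y_i)$ with $\lambda_i \in \CC$.
As $(c,\lambda)$ varies, the equations $\alpha_j g + \beta_j = c$ give a dense open set of hyperplane sections for the rational map with homogeneous coordinates
\[ \alpha_j \varphi + \beta_j, \quad 1, \quad \alpha_j h, \quad \alpha_j h y_1, \quad \dots, \quad \alpha_j h y_N . \]
This map is an immersion on a smooth dense open set.
Since $n \geq 2$, Recollection~\ref{rec:pi1}(3) shows that a general $\lambda$ works for every $j$.
\end{proof}

\begin{observation}\label{obs:residue}
Let $D \subset X$ be a stratum of codimension $1$.
Since $X$ is normal, the link of $D$ is a circle.
So the open set $U \cup D$ is a topological manifold, and $H^2(U \cup D,U;\ZZ) = \ZZ$ by the Thom isomorphism.
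The coboundary
\[ \res_D \colon H^1(U;\ZZ) \to H^2(U \cup D,U;\ZZ) = \ZZ \]
is evaluation on a meridian of $D$.
The same applies to $D' \subset Y$.
By Observation~\ref{obs:comparison}, there is a sign $\varepsilon_D$ with $\res_D \circ\, \Phi^* = \varepsilon_D \res_{D'}$.
\end{observation}

\begin{proposition}\label{prop:pencil}
Let $w \in K$ be primitive, and consider a comparison for which $w$ and $w-1$ are units on $U$.
There are a primitive function $\tilde w \in \CC(Y)$ and a sign $\varepsilon(w)$ with the following property.
Whenever $b \in \CC$ and $w - b$ is a unit on $U$, there is a $\tilde b \in \CC$ such that
\[ \dv(\tilde w - \tilde b) = \dv(w-b)' \qquad \text{and} \qquad \Phi^*[\tilde w - \tilde b] = \varepsilon(w)\,[w-b] \in H^1(U;\ZZ) . \]
Moreover $\tilde 0 = 0$ and $\tilde 1 = 1$.
\end{proposition}

\begin{proof}
Put $B = \PP^1 \smallsetminus w(U)$, a finite set containing $0$, $1$, and $\infty$.
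The equivalence $\Phi_U$ identifies $\Sigma(U)$ with $\Sigma(U')$.
By Recollection~\ref{rec:pi1}(4), the component defined by $w$ corresponds to the component defined by a surjection $g \colon U' \to C$ with connected general fiber.
Both $w$ and $g$ are surjective on $H_1$, so their kernels on $H_1$ correspond.
Hence there is an isomorphism
\[ \lambda \colon H^1(\PP^1 \smallsetminus B;\ZZ) \to H^1(C;\ZZ) \qquad \text{with} \qquad \Phi^* g^* \lambda = w^* . \]

For $b \in B$, let $F_b$ be the Weil divisor $w^*(b)$ on $X$.
These divisors are nonzero and supported on $X \smallsetminus U$, and no two of them share a component.
Identify $H^1(\PP^1 \smallsetminus B;\ZZ)$ with the group of $a \in \ZZ^B$ of sum zero.
If the closure of $D$ has multiplicity $m > 0$ in $F_b$, then $\res_D(w^*a) = m a_b$.
If it occurs in no $F_b$, then $\res_D(w^*a) = 0$.
So every nonzero class $w^*a$ has a nonzero residue.
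By Observation~\ref{obs:residue}, the same is true of $g^*\lambda(a)$.
Classes pulled back from the smooth compactification of $C$ have no residues, so that compactification has genus $0$.
Thus $C = \PP^1 \smallsetminus \tilde B$ with $|\tilde B| = |B|$, and the same description of residues applies to $g$.

Let $D$ have multiplicity $m > 0$ in $F_b$.
Then $\res_{D'} \circ\, g^* \neq 0$, so $D'$ has multiplicity $\tilde m > 0$ in $g^*(\tilde b)$ for some $\tilde b \in \tilde B$, and
\[ m\, a_b = \varepsilon_D\, \tilde m\, \lambda(a)_{\tilde b} \qquad \text{for all } a . \]
The functionals $a_b$ and $\lambda(a)_{\tilde b}$ are both surjective onto $\ZZ$.
Hence $m = \tilde m$ and $a_b = \varepsilon_D \lambda(a)_{\tilde b}$.
Since $|B| \geq 3$, distinct coordinate functionals on the sum-zero lattice are not proportional.
So $\tilde b$ and $\varepsilon_b = \varepsilon_D$ depend only on $b$, and $b \mapsto \tilde b$ is a bijection.
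Running the argument from $Y$ to $X$ as well shows that $g^*(\tilde b) = F_b'$.
Finally, $\sum_b \varepsilon_b \lambda(a)_{\tilde b} = \sum_b a_b = 0$ for all $a$, which forces the $\varepsilon_b$ to be equal.

Let $\varepsilon(w)$ be their common value, and let $\tilde w$ be $g$ written in the coordinate on $\PP^1$ for which $\tilde b = b$ when $b = 0,1,\infty$.
\end{proof}

\begin{convention}\label{conv:sign}
Fix a primitive function $w_0 \in K$.
Replacing $Y$ by $\overline{Y}$ changes every sign $\varepsilon_D$.
From now on we consider only comparisons with $\varepsilon(w_0) = 1$.
\end{convention}

\subsection{The field homomorphism}\label{subsec:field}

On a normal variety, the divisor of a rational function determines where it is regular, and where it is regular and vanishes.
On a normal projective variety, it also determines the function up to a scalar.
We use both facts repeatedly.

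\begin{proposition}\label{prop:field}
To each $f \in K$ one can associate an eventually defined function $f^\tau \in \CC(Y)$ such that each instance of the following holds eventually:
\begin{enumerate}
\item We have $\dv(f^\tau) = \dv(f)'$ for $f \neq 0$. In particular, a constant $c$ is sent to a constant $\tau(c)$.
\item We have $1^\tau = 1$, $(f_1f_2)^\tau = f_1^\tau f_2^\tau$, and $(f_1+f_2)^\tau = f_1^\tau + f_2^\tau$.
\item If $w$ is primitive and $b \in \CC$, then $w^\tau = \tilde w$ and $\tau(b) = \tilde b$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:primitive}, each $f \in K^\times$ is a quotient $fg/g$ of primitive functions.
So Proposition~\ref{prop:pencil} gives a function $\hat f$ on $Y$ with divisor $\dv(f)'$, unique up to a scalar.
If $f$ is a unit at a point $x$, then $\hat f$ is a unit at $x'$.
If $w$ is primitive and regular at $x$ with $w(x) = 1$, then $\tilde w(x') = 1$, because $\dv(\tilde w - 1) = \dv(w-1)'$.

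First we define $\tau$.
Let $f$ be a unit at two distinct points $x$ and $z$.
We claim that $f(x) = f(z)$ implies $\hat f(x') = \hat f(z')$.
Scale $f$ so that the common value is $1$.
Lemma~\ref{lem:primitive} gives a $g$ with $g(x) = g(z) = 1$ such that $g$ and $fg$ are primitive.
Then $\widetilde{fg}/\tilde g$ is a choice of $\hat f$, and it equals $1$ at both $x'$ and $z'$.
This proves the claim.
It follows that
\[ \tau_{x,z}\big(f(x)/f(z)\big) = \hat f(x')/\hat f(z') \]
is a well-defined multiplicative function on $\CC^\times$ with nonzero values.
Applying the claim to functions with $f(x) = f(x_1)$ shows that $\tau_{x,z} = \tau_{x_1,z}$ for $x_1 \neq z$.
The same holds in the second variable.
So $\tau = \tau_{x,z}$ is independent of the pair $(x,z)$.

Let $f^\tau$ be the multiple of $\hat f$ for which
\[ f^\tau(x') = \tau(f(x)) \]
at one point $x$ where $f$ is a unit.
By the definition of $\tau$, this formula then holds at each such point.
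Put $0^\tau = 0$.
This gives (1) and multiplicativity.

Let $w$ be primitive.
Evaluating at the partner of a point where $w = 1$ shows that $w^\tau = \tilde w$.
The functions $(1-w)^\tau$ and $1 - w^\tau$ have the same divisor, and both equal $1$ at the partner of a point where $w$ is regular and vanishes.
Hence
\[ (1-w)^\tau = 1 - w^\tau . \]
Using a point where $w = -1$ gives $1 - \tau(-1) = \tau(2) \neq 0$.
Since $\tau(-1)^2 = 1$, we get $\tau(-1) = -1$.
Taking $w = -f_1/f_2$ now shows that additivity holds whenever $f_1/f_2$ is primitive.

For additivity in general, we may assume that $f_1$, $f_2$, and $f_1 + f_2$ are nonzero.
Choose $g$ such that $g/(f_1+f_2)$, $g/f_2$, and $(f_2+g)/f_1$ are primitive.
Then
\[ (f_1+f_2)^\tau + g^\tau = (f_1+f_2+g)^\tau = f_1^\tau + (f_2+g)^\tau = f_1^\tau + f_2^\tau + g^\tau . \]
Finally, $\tilde w - \tilde b$ and $(w-b)^\tau = \tilde w - \tau(b)$ have the same divisor, so $\tilde b = \tau(b)$.
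\end{proof}

\begin{construction}\label{constr:regular}
If $f$ is regular on an open set $W \subset X$ with zero set $Z$, then $f^\tau$ is regular on $W'$ with zero set $Z'$, by Proposition~\ref{prop:field}(1).

Now let $f$ be a regular function on a locally closed subvariety $A \subset X$.
Cover $A$ by finitely many open subsets of $X$ on which $f$ has regular extensions $f_i$.
The differences $f_i - f_j$ vanish on $A$, so the $f_i^\tau$ glue to a regular function $f^\tau$ on $A'$.
For the same reason, $f^\tau$ is independent of the choices.
The assignment $f \mapsto f^\tau$ respects sums, products, and restriction to subvarieties.
In particular, a morphism $f \colon A \to \CC_B$ gives a morphism $f^\tau \colon A' \to \CC_{\tau(B)}$.
\end{construction}

\section{Punctured lines \& algebraic constants}\label{sec:lines}

So far nothing prevents $\tau$ from acting on algebraic numbers by an arbitrary Galois automorphism.
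In \S\ref{subsec:theta} we refine $\tau$ to a system of homotopy equivalences of punctured lines.
In \S\ref{subsec:belyi} we use these to show that $\tau$ fixes $\Qbar$.
From now on, $B$ denotes a finite subset of $\CC$ with at least two elements.

\subsection{Homotopy equivalences of punctured lines}\label{subsec:theta}

\begin{proposition}\label{prop:theta}
For each $B$ there is an eventually defined homotopy equivalence $\theta_B \colon \CC_B \to \CC_{\tau(B)}$ such that:
\begin{enumerate}
\item On $H_1$, the map $\theta_B$ sends the positive loop around $b \in B$ to the positive loop around $\tau(b)$.
\item If $A \subset X$ is a smooth locally closed subvariety with $\dim A < n$ and $f \colon A \to \CC_B$ is a nonconstant morphism, then eventually $\theta_B \circ f \simeq f^\tau \circ \Phi_A$.
\end{enumerate}
Moreover, $\varepsilon(w) = 1$ for every primitive $w$.
\end{proposition}

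\begin{proof}
Let $w$ be primitive, and let $W \subset X$ be the open set where $w$ is regular and takes values in $\CC_B$.
Then $W'$ is the open set where $w^\tau$ is regular and takes values in $\CC_{\tau(B)}$.
We first construct a homotopy equivalence $\theta_{w} \colon \CC_B \to \CC_{\tau(B)}$ with
\begin{equation}\label{eq:thetaw}\tag{$*$}
\theta_w \circ w \simeq w^\tau \circ \Phi_W .
\end{equation}
Choose a cofinite set $C_0 \subset \CC_{\tau(B)}$ over which $w^\tau|_{U'}$ is a fiber bundle $V_0 \to C_0$ with connected fiber.
Let $N \subset \pi_1(V_0)$ be the image of the fundamental group of the fiber.
It is a finitely generated normal subgroup with quotient $\pi_1(C_0)$.
Put $F = \pi_1(\CC_B)$.
By Recollection~\ref{rec:pi1}, the composite
\[ q \colon \pi_1(V_0) \to \pi_1(W') \cong \pi_1(W) \to F \]
is surjective.
By Proposition~\ref{prop:pencil}, the classes $[w-b]$ correspond to $\pm[w^\tau - \tau(b)]$, and these vanish on $N$.
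So $q(N) \subset [F,F]$.
A finitely generated normal subgroup of infinite index in a free group is trivial.
Thus $q$ factors through $\pi_1(C_0)$.

Let $c \in \CC_{\tau(B)} \smallsetminus C_0$.
Take a small disk transverse to the divisor $w^\tau = c$ at a general point of one of its components.
The disk lies in $W'$.
Its boundary lies in $V_0$ and maps to a nonzero power of the loop around $c$.
Since $F$ is torsion-free, that loop dies in $F$.
So $q$ induces a surjection $\pi_1(\CC_{\tau(B)}) \to F$ of free groups of the same finite rank, which is necessarily an isomorphism.
Its inverse defines $\theta_w$, and \eqref{eq:thetaw} holds because $\pi_1(V_0) \to \pi_1(W')$ is surjective.
By Proposition~\ref{prop:pencil}, $\theta_w$ sends the homology class of the loop around $b$ to $\varepsilon(w)$ times that of the loop around $\tau(b)$.

Next we show that $\theta_u \simeq \theta_v$ for any two primitive functions $u$ and $v$.
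Choose smooth locally closed curves $A_1,A_2 \subset X$ with different closures, on which $u$ and $v$ respectively are regular and nonconstant.
By the Chinese remainder theorem and Lemma~\ref{lem:primitive}, there is a primitive $w$ that agrees generically with $u$ on $A_1$ and with $v$ on $A_2$.
After shrinking $A_1$, restricting \eqref{eq:thetaw} to it gives
\[ \theta_w \circ u|_{A_1} \simeq (u|_{A_1})^\tau \circ \Phi_{A_1} \simeq \theta_u \circ u|_{A_1} . \]
So $\theta_w \simeq \theta_u$ by Lemma~\ref{lem:cancel}.
In the same way, $\theta_w \simeq \theta_v$.

Put $\theta_B = \theta_{w_0}$.
Then (1) and the assertion about signs follow from Convention~\ref{conv:sign}.
For (2), Lemma~\ref{lem:primitive} gives a primitive $w$ that agrees generically with $f$ on $A$.
By \eqref{eq:thetaw}, the two maps are homotopic on a dense open subset of $A$.
That subset surjects on $\pi_1(A)$, and $\CC_{\tau(B)}$ is aspherical, so they are homotopic on $A$.
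\end{proof}

\begin{corollary}\label{cor:units}
If $f$ is a unit on an open set $W \subset X$, then eventually $\Phi^*[f^\tau] = [f]$ in $H^1(W;\ZZ)$.
\end{corollary}

\begin{proof}
Restriction from $W$ to $U$ is injective on $H^1$.
Write $f$ as a quotient of primitive functions and apply Proposition~\ref{prop:pencil}, in which all signs are now $1$.
\end{proof}

\begin{corollary}\label{cor:natural}
Let $\beta \in \QQ[x]$ be a nonconstant polynomial that maps $\CC_{B_1}$ into $\CC_B$.
Then eventually $\theta_B \circ \beta \simeq \beta \circ \theta_{B_1}$.
\end{corollary}

\begin{proof}
Choose a smooth curve $A \subset X$ and a nonconstant morphism $f \colon A \to \CC_{B_1}$.
We have $(\beta f)^\tau = \beta f^\tau$, so $\theta_B \beta f \simeq \beta f^\tau \Phi \simeq \beta \theta_{B_1} f$.
Now apply Lemma~\ref{lem:cancel}.
\end{proof}

\noindent The case $\beta = x$ says that the maps $\theta_B$ are compatible with enlarging $B$.

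\subsection{Algebraic numbers are fixed}\label{subsec:belyi}

\begin{proposition}\label{prop:belyi}
Let $B \subset \Qbar$.
Then eventually $\tau$ fixes each element of $B$, and $\theta_B$ is homotopic to the identity.
\end{proposition}

\begin{proof}
Belyi's algorithm \cite{Bel} gives a nonconstant polynomial $\beta \in \QQ[x]$ whose finite critical values lie in $\{0,1\}$ and which maps $B \cup \{0,1\}$ into $\{0,1\}$.
By Corollary~\ref{cor:natural} and Lemma~\ref{lem:cancel}, we may enlarge $B$ to $\beta^{-1}(\{0,1\})$.
Then $\beta \colon \CC_B \to \CC_{\{0,1\}}$ is a finite covering, and $\tau(B) = B$ because $\beta$ has rational coefficients.

The map $\theta_{\{0,1\}}$ is the identity on $H_1$.
By Nielsen's theorem $\operatorname{Out}(F_2) \cong \operatorname{GL}_2(\ZZ)$, it is homotopic to the identity.
So $\beta \theta_B \simeq \beta$ by Corollary~\ref{cor:natural}.
Lifting this homotopy shows that $\theta_B$ is homotopic to a deck transformation $\delta$ of $\beta$.
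Such a $\delta$ extends to an affine automorphism of $\CC$.
Proposition~\ref{prop:theta}(1) shows that $\delta(b) = \tau(b)$ for all $b \in B$.
In particular $\delta$ fixes $0$ and $1$, so it is the identity.
\end{proof}

\begin{notation}\label{ntn:t}
Let $R \subset \CC$ be as in Recollection~\ref{rec:spread}, and choose a finite presentation of $R$ over $\Qbar$.
Eventually $\tau$ fixes the coefficients of the relations.
So applying $\tau$ to the generators defines a point $t \in T_R$.
For each $r \in R$ we eventually have $t(r) = \tau(r)$.
In particular, $t$ is compatible with enlarging $R$.
\end{notation}

\section{Identifying the fiber}\label{sec:fiber}

We now apply $\tau$ to projective coordinates on $X$.
This gives a morphism $Y \to X_t$, and we use the homotopy equivalences $\Phi_A$ a second time to see that it is an isomorphism.

\begin{theorem}\label{thm:fiber}
Fix an embedding $X \subset \PP^N$ and a model of it over $R$.
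Eventually there is an isomorphism $\psi \colon Y \to X_t$.
For each locally closed $A \subset X$ and each regular function $f$ on $A$, with models over $R$, we eventually have $\psi(A') = A_t$ and $f^\tau = f_t \circ \psi$.
\end{theorem}

\begin{proof}
Enlarging $R$ does not change $X_t$, so we do this freely.
Choose homogeneous coordinates $x_0,\dots,x_N$ such that none vanishes identically on $X$, and such that $x_0,\dots,x_n$ have no common zero on $X$.
These last define a finite morphism $\pi \colon X \to \PP^n$, say of degree $d$.
Also fix a stratification $P_1$ of $X$.
We may assume that every fiber of the model is a normal variety, finite of degree $d$ over $\PP^n$.
We may further assume that the model of each stratum of $P_1$ is smooth over $R$ and is a topological fiber bundle over $T_R$.

Put $X_a = X \cap \{x_a \neq 0\}$.
The open sets $X_a'$ cover $Y$, and the regular functions $(x_b/x_a)^\tau$ on them glue to a morphism $\psi \colon Y \to \PP^N$.
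For a homogeneous polynomial $G$ of degree $e$ over $R$, Proposition~\ref{prop:field} gives
\[ (G/x_a^e)^\tau = (G_t/x_a^e) \circ \psi . \]
So $\psi$ maps $Y$ into $X_t$.
Together with Construction~\ref{constr:regular}, this formula also gives $\psi^{-1}(A_t) = A'$ and $f^\tau = f_t \circ \psi$.

We show that $\psi \colon Y \to X_t$ is birational.
Put $z_i = x_i/x_0$ for $1 \leq i \leq n$, and let $O \subset X_0$ be the finite set of their common zeros.
The coboundary of $[z_i]$ is a class $\xi_i \in H^2(X_0, X_0 \cap X_i;\ZZ)$.
The product
\[ \xi_1 \cdots \xi_n \in H^{2n}(X_0, X_0 \smallsetminus O;\ZZ) = H^{2n}(X, X \smallsetminus O;\ZZ) \]
is the pullback under $\pi$ of the class of the point $[1:0:\dots:0]$.
Its image in $H^{2n}(X;\ZZ) = \ZZ$ is therefore $d$.
The same construction with the $z_i^\tau$ computes the degree of $\pi_t \psi \colon Y \to \PP^n$.
By Observation~\ref{obs:comparison} and Corollary~\ref{cor:units}, the isomorphism $\Phi^* \colon H^{2n}(Y;\ZZ) \to H^{2n}(X;\ZZ)$ matches the two classes.
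So $\pi_t \psi$ has degree $d$.
Hence $\psi$ is surjective of degree $1$.

We show that $\psi$ is finite.
Let $S$ be a stratum of $P_1$.
Then $\psi \colon S' \to S_t$ is a proper surjection of varieties of the same dimension, say of degree $e > 0$.
For $\alpha \in H^*(S_t;\QQ)$, the projection formula in Borel--Moore homology reads
\[ \psi_*(\psi^*\alpha \cap [S']) = e\,\alpha \cap [S_t] . \]
Since $S_t$ is smooth, Poincar\'e duality shows that $\psi^* \colon H^*(S_t;\QQ) \to H^*(S';\QQ)$ is injective.
But $S' \simeq S \cong S_t$, so the Betti numbers agree and $\psi^*$ is bijective.
In particular, the restriction to $S'$ of an ample class on $Y$ is pulled back from $S_t$.
Thus no fiber of $\psi$ over $S_t$ contains a complete curve.

So $\psi$ is finite and birational.
Its target is normal, hence it is an isomorphism.
\end{proof}

\section{Equivalences are parallel transports}\label{sec:transport}

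It remains to identify $\Phi$ itself.
In \S\ref{subsec:path} we find a path from $t_0$ to $t$ that induces $\theta_B$.
In \S\ref{subsec:end} we pass from punctured lines to curves, and from curves to smooth varieties.

\subsection{Constructing the path}\label{subsec:path}

\begin{notation}
Say that $R$ \emph{splits} $B$ if it contains $B$ and the inverses of the differences of distinct elements of $B$.
Then the spaces $\CC_{s(B)}$, for $s \in T_R$, form a fiber bundle over $T_R$.
For a path $\gamma$ from $t_0$ to $s$, write $\gamma_* \colon \CC_B \to \CC_{s(B)}$ for the homotopy class of parallel transport.
On $H_1$ it sends the loop around $b$ to the loop around $s(b)$.
\end{notation}

\begin{proposition}\label{prop:path}
Suppose that $R$ splits $B$.
Then eventually there is a path $\gamma$ from $t_0$ to $t$ in $T_R$ with $\theta_B \simeq \gamma_*$.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:natural} and Lemma~\ref{lem:cancel}, the statement for a larger pair $(R,B)$ implies the statement for a smaller one.
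We induct on the transcendence degree $d$ of $R$.
The case $d = 0$ is Proposition~\ref{prop:belyi}.

Let $d > 0$.
Choose an algebraically closed field $k \subset \CC$ of transcendence degree $d-1$, and an element $\xi \in R$ transcendental over $k$, such that $R$ is algebraic over $k(\xi)$.
Enlarge $B$ so that it contains generators of $R$ and is stable under conjugation over $k(\xi)$.
Then $B$ is the set of roots of $p(\xi,y)$ for a monic separable polynomial $p \in k(x)[y]$.
Choose $h \in k[x]$, with at least two distinct roots, such that $k[x,h^{-1}]$ contains the coefficients of $p$ and the inverse of its discriminant.
Put
\[ M = \{ (x,y) \in \CC^2 \mid h(x) \neq 0,\ p(x,y) \neq 0 \} . \]
This surface is defined over $k$, and $\CC_B$ is its intersection with the line $x = \xi$.
The plan is to compare that line with a general line defined over $\QQ$.

Since $n \geq 2$, there is a smooth morphism $f = (v,u)$ from a dense open subset of $X$ to $\CC^2$.
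Adding a constant to $v$, we may assume that the image meets the line $x = \xi$.
Put $A = f^{-1}(M)$, and let $A_\xi$ be a connected component of $A \cap \{v = \xi\}$.
Then $A_\xi$ is smooth and $u \colon A_\xi \to \CC_B$ is nonconstant.
Lines defined over $\QQ$ are Zariski dense among all lines.
So by Recollection~\ref{rec:pi1}(3) there is a line $L = \{y = ax+c\}$, with $a,c \in \QQ$, such that $A_L = A \cap f^{-1}(L)$ is irreducible and $\pi_1(A_L) \to \pi_1(A)$ is surjective.
The coordinate $x$ identifies $L \cap M$ with $\CC_E$ for a finite set $E \subset k$.
The variety $A_L$ is smooth, and $v \colon A_L \to \CC_E$ is nonconstant.

Choose a smooth $R_1 \subset k$ that splits $E$ and over which $h$, $p$, the inverse of the discriminant, and the inclusion $\CC_E \subset M$ are all defined.
Let $\cM \subset T_{R_1} \times \CC^2$ be the resulting model of $M$, and put $R_2 = R_1[\xi,h(\xi)^{-1}]$.
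Since $\xi$ is transcendental over $R_1$, forgetting $y$ defines a map
\[ \cM \to T_{R_2} = \{ (s,x) \in T_{R_1} \times \CC \mid h_s(x) \neq 0 \} . \]
This is a fiber bundle, with fiber $\CC_B$ over $t_0$ and fiber $\CC_{\tau(B)}$ over $t$.
The fundamental group of a fiber injects into $\pi_1(\cM)$: the kernel is the image of $\pi_2(T_{R_2})$, which is central, and a nonabelian free group has trivial center.

The functions $h(v)$ and $p(v,u)$ are units on $A$, so $f^\tau = (v^\tau,u^\tau)$ maps $A'$ into $M_t$.
We thus have two maps
\[ f,\ f^\tau \Phi_A \colon A \to \cM . \]
By induction, $\theta_E$ is a parallel transport along a path in $T_{R_1}$.
Proposition~\ref{prop:theta}(2), applied to $v \colon A_L \to \CC_E$, now shows that the two maps are homotopic on $A_L$.
Since $\pi_1(A_L) \to \pi_1(A)$ is surjective, they induce the same homomorphism on $\pi_1(A)$ up to change of base point.
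So for a point $z \in A_\xi$, there is a path $\delta$ in $\cM$ from $f(z)$ to $f^\tau\Phi(z)$ that conjugates $f_*$ to $(f^\tau \Phi)_*$ on $\pi_1(A,z)$.

On $A_\xi$ the two maps land in the fibers of $\cM \to T_{R_2}$ over $t_0$ and $t$, where they are given by $u$ and $u^\tau \Phi$.
So $\delta$ projects to a path $\gamma$ from $t_0$ to $t$ in $T_{R_2}$.
Represent $\gamma_*$ by a homotopy in which the point $f(z)$ follows $\delta$.
The two homomorphisms
\[ (\gamma_* u)_*,\ (u^\tau \Phi)_* \colon \pi_1(A_\xi,z) \to \pi_1(\CC_{\tau(B)}) \]
then become equal in $\pi_1(\cM)$, and hence are equal.
Therefore $\gamma_* u \simeq u^\tau \Phi \simeq \theta_B u$ on $A_\xi$.
Lemma~\ref{lem:cancel} gives $\gamma_* \simeq \theta_B$.

Finally, put $R_3 = R_2[B]$.
This ring contains $R$ and splits $B$.
It is a factor of the splitting algebra of $p$ over the smooth ring $R_2$, so it is finite \'etale over $R_2$.
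Lift $\gamma$ to a path in $T_{R_3}$ that starts at $t_0$, and let $s$ be its endpoint.
Comparing the actions of $\gamma_*$ and $\theta_B$ on $H_1$ gives $s(b) = \tau(b)$ for all $b \in B$.
As $s$ and $t$ also agree on $R_2$, we conclude that $s = t$.
\end{proof}

\subsection{From punctured lines to smooth varieties}\label{subsec:end}

\begin{recollection}\label{rec:artin}
The Zariski topology of a smooth variety has a basis of open sets that are iterated fibrations in hyperbolic curves; see \cite[Expos\'e XI, 3.3]{SGA4} and \cite[\S6]{SS}.
We call them \emph{Artin neighborhoods}.
They are aspherical, and their fundamental groups have trivial center.
\end{recollection}

\begin{lemma}\label{lem:curve}
Let $W$ be a smooth variety of positive dimension.
There are a finite set $\cU$ of dense open subsets of $W$ and a smooth locally closed curve $C \subset \bigcap_{V \in \cU} V$ with the following property.
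If a natural self-equivalence of the diagram of homotopy types formed by $C$, the members of $\cU$, and $W$ is homotopic to the identity on $C$, then it is homotopic to the identity on $W$.
The same holds after removing finitely many points from $C$.
\end{lemma}

\begin{proof}
The Artin neighborhoods containing a given point of $W$ form a cofiltered poset.
So by \cite[Theorem A.3.1]{HA}, the homotopy type of $W$ is the colimit of those of its Artin neighborhoods.
This is the filtered colimit of the colimits over finite subposets, and $W$ has the homotopy type of a finite complex.
Hence there is a finite poset $\cU$ of Artin neighborhoods such that $\colim_{V \in \cU} V \to W$ has a section in $\Spc$.
By parts (1) and (3) of Recollection~\ref{rec:pi1}, there is a smooth curve $C \subset \bigcap V$ that surjects on $\pi_1(V)$ for each $V \in \cU$.
This remains true after removing points from $C$.

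Let $\Psi$ be a self-equivalence as in the statement.
Each $V \in \cU$ is aspherical, so $\Psi_V$ is homotopic to the identity.
The space of natural endomorphisms of the diagram $\cU$ is the limit of the spaces $\Map(V_1,V_2)$ over the twisted arrow category of $\cU$.
Both $\Psi|_{\cU}$ and the identity lie in the limit of the components of the inclusions $V_1 \subset V_2$.
Such a component is the classifying space of the centralizer of the image of $\pi_1(V_1)$ in $\pi_1(V_2)$.
That centralizer is the center of $\pi_1(V_2)$, which is trivial.
So the limit of these components is contractible, and $\Psi|_{\cU}$ is homotopic to the identity as a natural transformation.
Thus $\Psi_W$ and the identity agree on $\colim_{V \in \cU} V$, and composing with the section finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We must show that (1) and (2) hold eventually.
Since $\psi$ is allowed to be antiholomorphic, we may adopt Convention~\ref{conv:sign}.
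The point $t_0$ factors through a morphism $\Spec R \to T$.
Pulling back along it, we may assume that $T = \Spec R$ and $\cX \subset \PP^N_R$, and we may enlarge $R$.
Assertion (1) is then Theorem~\ref{thm:fiber}.
We use $\psi$ to identify $Y$ with $X_t$.

For each $W_j$ of positive dimension, choose $\cU_j$ and $C_j$ as in Lemma~\ref{lem:curve}.
By Riemann--Roch, the smooth compactification of $C_j$ has a rational function $u_j$ with exactly two poles, just one of which is simple.
A deck transformation of $u_j$ fixes the simple pole, where $u_j$ is unramified, so it is trivial.
For $B$ large enough, we may shrink the curves so that every $u_j \colon C_j \to \CC_B$ is a finite covering.

Enlarge $R$ so that it splits $B$ and the $u_j$ have finite \'etale models.
Also arrange that $\cX$ is topologically locally trivial over $T_R$, compatibly with the $\cZ_i$ and with the models of all the $W_j$, the $C_j$, and the members of the $\cU_j$.
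Let $\gamma$ be the path given by Proposition~\ref{prop:path}.
A trivialization along $\gamma$ gives a homeomorphism $g \colon X \to X_t$, which carries each of these subvarieties $A$ onto $A_t = A'$.
In particular, (2) holds for those $W_j$ that are points.

Fix one of the remaining indices $j$, and drop it from the notation.
Applying the model of $u$ to the trivialization shows that $u_t \circ g|_C \simeq \gamma_* \circ u$.
By Propositions~\ref{prop:path} and~\ref{prop:theta},
\[ u_t \circ g|_C \simeq \gamma_* \circ u \simeq \theta_B \circ u \simeq u^\tau \circ \Phi_C = u_t \circ \Phi_C . \]
So $\Phi_C \circ (g|_C)^{-1}$ is homotopic to a deck transformation of $u_t$.
The covering $u_t$ is topologically isomorphic to $u$, so it has no nontrivial deck transformations.
Hence $\Phi_C \simeq g|_C$.
Lemma~\ref{lem:curve}, applied to $g^{-1}\Phi$, gives $\Phi_W \simeq g|_W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
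Spread $X$ out to a smooth projective family over a smooth ring $R$, and apply Theorem~\ref{thm:main} with $W_1 = X$.
Then $Y$ or $\overline{Y}$ is a fiber of this family over the connected manifold $T_R$, and $\psi \circ \Phi_X$ is homotopic to a parallel transport.
By Ehresmann's theorem, a parallel transport is homotopic to a diffeomorphism.
\end{proof}

\end{document}
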